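\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{tho}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathscr B}
\newcommand{\D}{\mathcal D}
\newcommand{\V}{\mathcal V}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\PP}{\mathsf P}
\newcommand{\LL}{\mathsf L}
\newcommand{\n}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}
\title{On the Terminal Orientation of a Symmetric Rigid Body\\
Falling in a Navier--Stokes Liquid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{1}

\begin{abstract}
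We study the free fall of a rigid body of small effective weight $\la$ in an unbounded Navier--Stokes liquid. We prove that every homogeneous ellipsoid tends to a steady vertical fall along a principal axis. This holds for all Leray--Hopf solutions, whatever their initial kinetic energy. If released from rest, the ellipsoid ends broadside-on, with a shortest axis vertical, for all initial orientations outside a set of measure $O(\la^{3/4})$. The same is true of long and of flat circular cylinders, and an analogous result holds for all bodies with three planes of symmetry whose inertial torque satisfies a sign condition. Every homogeneous body of revolution approaches the set of its steady falls, with no such condition.
\end{abstract}

\section*{Introduction}
Let $\B$ be a rigid body that moves freely in a Navier--Stokes liquid occupying the rest of $\R^3$. When no force acts on $\B$ and the data are small, the coupled system goes to rest \cite{EMT,GaLTB,MT}, and Galdi and Maremonti \cite{GM} have shown that its kinetic energy tends to zero.

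The question behind much of this theory concerns, however, a body driven by gravity. It is a familiar observation that a disk or a rod sinking slowly in a viscous liquid turns until it offers its broad side to the stream, and then falls steadily. Do the equations of motion predict this? In \cite[Section 2]{GaLTB}, Galdi singles out the large-time behavior of a falling body as a major open problem. He conjectures that, for small effective weight, a body with fore-and-aft symmetry, such as a homogeneous cylinder, approaches the stable configuration seen in experiments.

Steady falls were constructed by Weinberger \cite{We} and Serre \cite{Se}, and the latter also obtained global weak solutions; see \cite{GaRev}. For symmetric bodies the Stokes approximation gives no torque, so that the orientation is decided by the inertia of the liquid. The inertial torque on a body in {\em prescribed} translation was computed by formal expansions in \cite{Cox} for nearly spherical bodies, in \cite{KC} for slender ones, and in \cite{DMS} for spheroids. Galdi and Vaidya \cite{GV} justified the first-order formula for the torque, and used it to discuss the orientations of steady fall and their stability in a quasi-steady sense. As for the evolution problem, a steady flow is known to be attained when the body translates in a prescribed way \cite{GHS,HM,Pa}, and Hishida \cite{Hi} proved the stability of small nontrivial motions of a free {\em ball} under small disturbances. None of these results determines the terminal orientation of a free body.

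In this article we do so for symmetric bodies of small effective weight $\la$. Theorem \ref{T1} concerns bodies with three planes of symmetry, under a sign condition on three Stokes integrals. For a body of revolution with fore-and-aft symmetry, the condition only asks that one such integral be nonzero. We show that every weak solution, of arbitrary initial energy, tends to a steady fall along a principal axis, and we identify the axis selected by a body released from rest. In Theorem \ref{T2} we verify the sign condition for all ellipsoids, by an explicit formula for their inertial torque, and for long and flat cylinders. For these bodies the conjecture thus holds, apart from a thin set of initial orientations, which cannot be dispensed with altogether (Remark \ref{R1}). Theorem \ref{T3} shows that any body of revolution approaches the set of its steady falls. We do not obtain a rate of convergence, nor the sign of the torque for cylinders of moderate aspect ratio.

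There are two main obstacles. A steady fall has infinite kinetic energy, so it cannot simply be subtracted in the energy inequality. Moreover, the torque is of order $\la^2$ and acts over times of order $\la^{-2}$, which is also the time the wake needs to form. We compare the solution with a Navier--Stokes flow in the whole space, driven by a smooth force that is carried along the {\em actual} path of the body. This flow contains the wake. Because the body descends, the old part of the wake has little effect on it, and this allows us to close an estimate in $L^2$ with respect to time. We rely on the weak-$L^3$ estimate of Meyer \cite{Me} and Yamazaki \cite{Ya}. Small flows driven by a force moving along a curve were considered in \cite{KZ}, and the treatment of large $L^2$ disturbances of a small scale-critical flow follows an idea used in \cite{KPS,HM}.

Section 2 contains the formulation, the analysis of the whole-space flow, and the reduction to an equation for the orientation (Proposition \ref{P1}). The theorems are stated and proved in Section 3.

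\section{Equations of Motion and Preparatory Results}
We take $\B$ to be the closure of a bounded Lipschitz domain with connected complement $\Omega$. Density and viscosity of the liquid are equal to $1$. The density $\rho$ of the body lies between two positive constants, and we set $\rho=1$ in $\Omega$. We assume $\int_\B(\rho-1)\neq0$ and choose the origin so that $\int_\B(\rho-1)x=0$. For a homogeneous body this is the centroid. Weight and buoyancy then reduce to a force $\la g$ applied at the origin, with $\la>0$ and $g\in S^2$. In a frame attached to $\B$ the equations are \cite{GaRev}
\begin{equation}\label{NS}
\begin{aligned}
&v_t+(v-V)\cdot\n v+\omega\times v=\dv\mathbb T(v,\pi),\quad \dv v=0\quad\text{in }(0,\infty)\times\Omega,\\
&v=V:=\xi+\omega\times x\ \text{ on }\partial\Omega,\qquad v\to0\ \text{ as }|x|\to\infty,\\
&\int_\B\rho\,(V_t+\omega\times V)\cdot\varphi+\int_{\partial\Omega}\varphi\cdot\mathbb T(v,\pi)\cdot n=\la\, g\cdot\varphi(0)\quad\text{for all rigid fields }\varphi,\\
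&\dot g=g\times\omega ,
\end{aligned}
\end{equation}
where $\mathbb T$ is the Cauchy stress tensor and $n$ points into $\B$. We extend $v$ by $V$ in $\B$, and prescribe $v(0)=v_0$, $g(0)=g_0\in S^2$.

We write $(\cdot,\cdot)$ for the scalar product of $L^2(\R^3)$, $\langle u,\varphi\rangle:=(\rho u,\varphi)$, $\|\cdot\|_{p,\infty}$ for the weak-$L^p$ norm, and $(\dv F)_i=\partial_jF_{ji}$. Let
\[
\D:=\{u\in L^6(\R^3):\n u\in L^2,\ \dv u=0\},\qquad
\D_\B:=\{u\in\D:\ u=\xi_u+\omega_u\times x\text{ in }\B\},
\]
with scalar product $(\n u,\n\varphi)$, and $\V:=\D_\B\cap L^2$. Clearly $|\xi_u|+|\omega_u|\le C\|\n u\|_2$.

{\em Throughout, $a\ls b$ means $a\le Cb$ with $C$ independent of $\la$, of time and of the solution. We always assume $\la\le\la_0$, with $\la_0$ small and depending only on the body.}

Fix $R_*$ with $\B\subset B_{R_*-3}$, and set $B_*:=B_{2R_*}$. Let $\chi_*\in C_0^\infty(B_*)$ be radial and equal to $1$ near $\overline{B_{R_*}}$. For solenoidal $u$ put $\Lambda u:=\chi_*u-\mathbb B(u\cdot\n\chi_*)$, where $\mathbb B$ is the Bogovskii operator of $\{R_*<|x|<2R_*\}$ \cite[Section III.3]{GaB}. Then $\Lambda u$ is solenoidal, equals $u$ in $B_{R_*}$, vanishes outside $B_*$, and $\|\Lambda u\|_{H^k}\ls\|u\|_{H^k(B_*)}$. By averaging $\mathbb B$ we may assume that $\Lambda$ commutes with orthogonal transformations.

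Given $v$, we introduce the skew-symmetric form
\[
\mathsf n(\varphi,\psi):=((v-V)\cdot\n\varphi,\psi)+\langle\omega\times\varphi,\psi\rangle .
\]
\begin{defi}
Let $v_0$ be in the $L^2$-closure of $\V$. A pair $(v,g)$ taking the initial data is a {\em weak solution} if $\dot g=g\times\omega$ and, for all $T>0$, $v\in C_w([0,T];L^2)\cap L^2(0,T;\V)$,
\begin{equation}\label{weak}
\langle v,\varphi\rangle\Big|_0^T=\int_0^T\big\{\langle v,\varphi_t\rangle+\mathsf n(\varphi,v)-(\n v,\n\varphi)+\la g\cdot\xi_\varphi\big\}dt
\end{equation}
for all $\varphi\in C^1([0,T];\V)$ of bounded support, and
\begin{equation}\label{EI}
\tfrac12\langle v,v\rangle\Big|_0^T+\int_0^T\|\n v\|_2^2\,dt\le\la\int_0^Tg\cdot\xi\,dt .
\end{equation}
\end{defi}
Weak solutions exist for all data \cite{Se}. By truncation with dilates of $\Lambda$ and mollification in time, \eqref{weak} extends to all $\varphi$ with
\begin{equation}\label{test}
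\varphi\in L^\infty(0,T;\V),\qquad \varphi_t,\ |x|\n\varphi\in L^\infty(0,T;L^2).
\end{equation}

We first study flows in the whole space. Set $[u](x):=\|u\|_{H^2(B_1(x))}$. Then $[uu']\ls[u][u']$ and, by a covering argument, $\|u\|_{H^2(B_R(x))}\le C_R\int_{B_{R+1}(x)}[u]$. In particular $\sup[u]\ls\|[u]\|_{3,\infty}$. Let $\PP$ be the Helmholtz projector in $\R^3$. The kernel $O_t$ of $e^{t\Delta}\PP$ satisfies the classical bounds $|\n^jO_t(x)|\le C_j(\sqrt t+|x|)^{-3-j}$. They give
\begin{align}
[e^{t\Delta}\PP\dv F]&\ls k_t*[F],\qquad k_t(x):=(1+t^{-1/2})(1+\sqrt t+|x|)^{-4},\label{ker}\\
[e^{t\Delta}\PP f](x)&\ls\|f\|_{H^2}(1+\sqrt t+|x-h|)^{-3}\quad\text{if }\operatorname{supp}f\subset h+\overline{B_*}.\label{ker0}
\end{align}
For $t\ge1$ this is immediate. For $t<1$ one uses the kernel bounds for the part of the datum away from $x$, and Plancherel's theorem for the part near $x$. The next lemma is Meyer's estimate \cite{Me}.

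\begin{lemma}\label{L1}
If $1<p<3$ and $\frac1q=\frac1p-\frac13$, then $\big\|\int_0^\infty k_t*G_t\,dt\big\|_{q,\infty}\ls\sup_t\|G_t\|_{p,\infty}$.
\end{lemma}
\begin{proof}
Let the supremum be $1$. From $\|k_t\|_1\ls t^{-1/2}$ and $\|k_t\|_\infty\ls t^{-2}$ we get $\|k_t*G_t\|_{p,\infty}\ls t^{-1/2}$ and $\|k_t*G_t\|_\infty\ls t^{-1/2-3/(2p)}$. So the integral over $(S,\infty)$ is bounded by $\alpha:=CS^{-3/(2q)}$, while that over $(0,S)$ is $O(S^{1/2})$ in $L^{p,\infty}$. The whole integral therefore exceeds $2\alpha$ on a set of measure $\ls(S^{1/2}/\alpha)^p\ls\alpha^{-q}$, and $S>0$ is arbitrary.
\end{proof}

A force $f=f(s,x)$, $s\in\R$, is called {\em admissible} if $\|f(s)\|_{H^2}\ls\la$ and each $f(s)$ is supported in a translate of $\overline{B_*}$. Nothing is required of the speed at which the support moves.

\begin{lemma}\label{L2}
For admissible $f$ there is a unique solution of
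\begin{equation}\label{mild}
U(s)=\int_{-\infty}^se^{(s-s')\Delta}\PP\big(f-\dv(U\otimes U)\big)(s')\,ds'
\end{equation}
with $\sup_s\|[U(s)]\|_{3,\infty}\ls\la$. If $f=0$ for $s<0$ and its support stays bounded on bounded time intervals, then $U(0)=0$ and $[U(s)](x)\le C_T(1+|x|)^{-3}$ for $0\le s\le T$.
\end{lemma}
\begin{proof}
By \eqref{ker0}, the integral of $[e^{t\Delta}\PP f(s-t)]$ over $t>S$ is $O(\la S^{-1/2})$ in $L^\infty$, and that over $t<S$ is $O(\la S^{1/4})$ in $L^2$. As in Lemma \ref{L1}, the whole integral is $O(\la)$ in $L^{3,\infty}$. Existence and uniqueness follow by contraction from \eqref{ker} and Lemma \ref{L1} with $p=3/2$. For the last claim, let $y_n(s):=\sup_x(1+|x|)^3[U_n(s)](x)$, where $U_n$ are the Picard iterates. Since $[U_n]\ls\la$, we have $y_{n+1}(s)\le C_T+C_T\int_0^s(s-s')^{-1/2}y_n(s')ds'$ on $[0,T]$. Hence $y_n$ is bounded there uniformly in $n$.
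\end{proof}

We need to know how the flow near the origin at time $0$ depends on the force applied at time $-\tau$. For $\tau\ge0$ put
\[
\hat\tau:=1+\tau,\qquad\mu_\tau(x):=(1+|x|/\hat\tau^{1/2})^{-7/2},\qquad|F|_\tau:=\|\mu_\tau[F]\|_{15/14,\infty}.
\]
\begin{lemma}\label{L3}
Let $U,\tilde U$ correspond to admissible forces $f,\tilde f$. Suppose that $(f-\tilde f)(-\tau)=\dv F(\tau)$ for $\tau\ge0$, where each $[F(\tau)]$ is bounded and
\[
|F(\tau)|_\tau\le\min\{M_0\,\hat\tau^{7/8},\,M_1\,\hat\tau^{11/8}\}.
\]
Then at time $0$ the difference $z:=U-\tilde U$ satisfies, for every $R$,
\begin{gather*}
\|z\|_{H^2(B_R)}\le C_RM_0,\\
\|\n z\|_{H^1(B_R)}+\|\PP\dv(U\otimes U-\tilde U\otimes\tilde U)\|_{L^2(B_R)}\le C_R(M_1+\la M_0).
\end{gather*}
\end{lemma}
\begin{proof}
We regard all fields as functions of $\tau=-s$. Then
\[
z=\K F-\K G,\qquad G:=U\otimes z+z\otimes\tilde U,\qquad\K F(\tau):=\int_\tau^\infty e^{(\sigma-\tau)\Delta}\PP\dv F(\sigma)\,d\sigma .
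\]
Since $(1+|y|)^{-1/2}$ is in the Lorentz space $L^{15,1}$, H\"older's inequality and scaling give, for any $F$,
\begin{equation}\label{far}
\int(\hat\sigma^{1/2}+|y|)^{-4}[F](y)\,dy\ls\hat\sigma^{-19/10}|F|_\sigma .
\end{equation}
We claim that, again for any $F$,
\begin{equation}\label{X}
\|\K F\|_X:=\sup_{\tau\ge0}\hat\tau^{-7/8}\|\mu_\tau[\K F(\tau)]\|_{5/3,\infty}\ls\sup_{\sigma\ge0}\hat\sigma^{-7/8}|F(\sigma)|_\sigma .
\end{equation}
Let the last supremum be $1$. We use \eqref{ker} and split the integral in $(\sigma,y)$ according to whether or not
\[
\sqrt{\sigma-\tau}+|x-y|\ge\tfrac12(\hat\sigma^{1/2}+|y|).
\]
By \eqref{far}, the region where this holds contributes at most
\[
C\int_\tau^\infty(1+(\sigma-\tau)^{-1/2})\,\hat\sigma^{-41/40}d\sigma\ls\hat\tau^{-1/40}
\]
at each $x$. Since $\|\mu_\tau\|_{5/3}=C\hat\tau^{9/10}$ and $\frac9{10}-\frac1{40}=\frac78$, this is as required. In the other region the triangle inequality gives $\hat\tau^{1/2}+|x|\ge\frac12(\hat\sigma^{1/2}+|y|)$. Thus $\mu_\tau(x)\ls(\hat\tau/\hat\sigma)^{7/8}\mu_\sigma(y)$ there, and Lemma \ref{L1} with $p=15/14$, $q=5/3$ completes the proof of \eqref{X}.

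Now $\|z\|_X<\infty$, because $[z]$ is bounded in $L^{3,\infty}$ and $\|\mu_\tau\|_{15/4}=C\hat\tau^{2/5}$. H\"older's inequality gives $|G(\tau)|_\tau\ls\la\hat\tau^{7/8}\|z\|_X$. So \eqref{X} implies
\[
\|z\|_X\ls M_0,\qquad\|\K G\|_X+|G(0)|_0\ls\la M_0 .
\]
The first of these proves the bound on $z$. For $\sigma\ge1$ a further derivative of the kernel gains a factor $\sigma^{-1/2}$, so by \eqref{far}
\[
\|\n\K F(0)\|_{H^1(B_R)}\le C_R\int_0^\infty(1+\sigma^{-1/2})\,\hat\sigma^{-1/2-19/10}|F(\sigma)|_\sigma\,d\sigma\le C_RM_1 .
\]
This proves the bound on $\n z$. Finally $\|\PP\dv G(0)\|_{L^2(B_R)}\le C_R|G(0)|_0$. Indeed, for the part of $G$ near $B_R$ we use that $\PP$ is bounded in $L^2$, and for the rest we use the kernel bound $|x-y|^{-4}$ and \eqref{far}.
\end{proof}

Next we attach to each orientation $g\in S^2$ a ``frozen'' state $v_g\in\D_\B$, equal to $\xi_g+\omega_g\times x$ in $\B$, such that
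\begin{equation}\label{frozen}
(\n v_g,\n\varphi)+((v_g-\xi_g)\cdot\n v_g,\varphi)=\la g\cdot\xi_\varphi\quad\text{for all $\varphi\in\V$ of bounded support.}
\end{equation}
{\em If $\omega_g=0$, then $(v_g,g)$ is a steady solution of \eqref{NS}, that is, a translational steady fall.}

For $a\in\R^3$ let $u_a,H_a\in\D_\B$ be the Stokes flows produced by a force $a$ and by a torque $a$:
\begin{equation}\label{uH}
(\n u_a,\n\varphi)=a\cdot\xi_\varphi,\qquad(\n H_a,\n\varphi)=a\cdot\omega_\varphi\qquad\text{for all }\varphi\in\D_\B .
\end{equation}
We recall \cite[Section V.3]{GaB} that if $W\in\D$ solves the homogeneous Stokes system outside a ball, then $|W|+|x||\n W|\le C|x|^{-1}$ for large $|x|$. The constant is controlled by the $L^2$ norm of $W$ on a fixed annulus, and one gains a factor $|x|^{-1}$ if the total force vanishes. Thus $\|W\|_{3,\infty}\ls\|\n W\|_2$. Also, $H_a$ and $|x|\n H_a$ are in $L^2$, and $\n H_a\in L^p$ for $1<p\le2$. As in \cite{Cox,GV}, the inertial correction is given by the reciprocal theorem: we define the quadratic map $\Gamma:\R^3\to\R^3$ by
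\begin{equation}\label{Gamma}
a\cdot\Gamma(g):=-\int_{\R^3}(u_g-\xi_{u_g})\cdot\n u_g\cdot H_a .
\end{equation}
We write $\phi_g=O_{\rm Lip}(\la^\alpha)$ if the supremum and the Lipschitz constant of $g\mapsto\phi_g$ on $S^2$ are both $\ls\la^\alpha$.

\begin{lemma}\label{L4}
There are solutions $v_g$ of \eqref{frozen}, $g\in S^2$, with the following properties.
\begin{enumerate}
\item[\rm(a)] $v_g=\la u_g+O_{\rm Lip}(\la^{15/8})$ in $H^1(B_R)$ for every $R$. Moreover $g\cdot\xi_g\ge2c_0\la$, with $c_0>0$ depending only on $\B$.
\item[\rm(b)] Let $U_g:=v_g-\Lambda v_g$. Then $U_g(x-s\xi_g)$ is the solution of Lemma \ref{L2} for a force $f_g(x-s\xi_g)$, where $f_g$ is supported in $\overline{B_*}$ and $f_g=O_{\rm Lip}(\la)$ in $H^3$.
\item[\rm(c)] $\omega_g=\la\,\omega_{u_g}+\la^2\Gamma(g)+O_{\rm Lip}(\la^{23/8})$.
\item[\rm(d)] If $O$ is orthogonal and $O\B=\B$, then $\xi_{Og}=O\xi_g$ and $\omega_{Og}=(\det O)\,O\omega_g$.
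\end{enumerate}
\end{lemma}
\begin{proof}
Let $E_\xi(x)=\int_0^\infty O_\tau(x+\tau\xi)d\tau$ be the Oseen fundamental solution, so that $\psi=T_\xi F:=E_\xi*\dv F$ solves
\[
-\Delta\psi-\xi\cdot\n\psi+\n p=\dv F,\qquad\dv\psi=0 .
\]
For $|\xi|=1$ one has $\n E_\xi\in L^{3/2,\infty}\cap L^p$ for $\frac43<p<\frac32$, and convolution with $\xi\cdot\n E_\xi$ is bounded in $L^p$ for $1<p<\infty$ \cite[Sections VII.3, VII.4]{GaB}. Under a change of $|\xi|$ the $L^{3/2,\infty}$ norm and these operator norms do not change, while $\|\n E_\xi\|_{24/17}=C|\xi|^{-1/8}$. Set $\|\psi\|_Y:=\|\psi\|_{L^6+L^{24}}+\|\psi\|_{H^1(B_*)}$. For $|\xi|$ comparable to $\la$, Young's inequality in Lorentz spaces, interpolation, and the interior $H^1$ estimate for the Stokes system give
\begin{equation}\label{Os}
\begin{gathered}
\|T_\xi F\|_{3,\infty}\ls\|F\|_{3/2,\infty},\quad\|T_\xi(\xi\otimes W)\|_{3,\infty}\ls\|W\|_{3,\infty},\quad\|T_\xi F\|_Y\ls\la^{-1/8}\|F\|_{3,\infty},\\
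\|T_\xi(v\otimes y)\|_Y+\|T_\xi(y\otimes v)\|_Y\ls(\|v\|_{3,\infty}+\|v\|_Y)\|y\|_Y .
\end{gathered}
\end{equation}

Let $\Pi$ be the orthogonal projection of $\D$ onto $\D_\B$. Let $\mathcal S$ be the set of solenoidal $\psi$ with $\|\psi\|_{3,\infty}\le C_0\la$ and $\|\psi\|_Y\le\la^{3/2}$; it is complete for the metric of $Y$. For $\psi\in\mathcal S$ define
\[
W:=\la u_g-(I-\Pi)\Lambda\psi,\qquad v:=W+\psi,\qquad\xi:=\xi_v,\qquad\Psi:=T_\xi(\xi\otimes W-v\otimes v).
\]
Here $v=\la u_g+\Pi\Lambda\psi+(\psi-\Lambda\psi)$ is rigid in $\B$, and $g\cdot\xi=\la\|\n u_g\|_2^2+O(\la^{3/2})\ge2c_0\la$. Further, $(\n W,\n\varphi)=\la g\cdot\xi_\varphi$ for $\varphi\in\D_\B$. In particular $W$ is a Stokes flow in $\Omega$, and $\|W\|_{3,\infty}\ls\|\n W\|_2\ls\la$, with constants independent of $C_0$. By \eqref{Os}, if $C_0$ is large and $\la$ small, then $\Psi\in\mathcal S$ and $\|\Psi\|_Y\ls\la^{15/8}$.

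Take a second pair $(\tilde\psi,\tilde g)$ and denote differences by $\delta$. Subtracting the two Oseen systems and using Liouville's theorem, we find
\[
\delta\Psi=T_\xi\big(\delta\xi\otimes(\tilde\Psi+\tilde W)+\xi\otimes\delta W-v\otimes\delta v-\delta v\otimes\tilde v\big).
\]
Hence $\|\delta\Psi\|_Y\ls\la^{7/8}(\|\delta\psi\|_Y+\la|\delta g|)$. There is thus a unique fixed point $\psi_g$, and $\psi_g=O_{\rm Lip}(\la^{15/8})$ in $Y$. Since $-\Delta\psi_g+\n p=-(v-\xi)\cdot\n v$, the corresponding $v=v_g$ satisfies \eqref{frozen}, and
\begin{equation}\label{vY}
v_g=\la u_g+O_{\rm Lip}(\la^{15/8})\quad\text{in }Y .
\end{equation}
With interior estimates this gives (a). Uniqueness of the fixed point gives (d).

The $L^6$ norm of $v_g$ on unit balls is uniformly $O(\la)$. Interior regularity for the steady equations therefore yields $\|v_g\|_{H^5(B_1(x))}\ls\|v_g\|_{L^2(B_2(x))}$ for $|x|\ge R_*-1$, so that $\|[U_g]\|_{3,\infty}\ls\la$. Applied to differences, it shows that $v_g=O_{\rm Lip}(\la)$ in $H^5(R_*<|x|<2R_*)$. Let $\pi_g$ be the pressure of $v_g$ with zero mean on this annulus, and put
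\[
f_g:=-\Delta U_g+(U_g-\xi_g)\cdot\n U_g+\n((1-\chi_*)\pi_g).
\]
This force has the stated support and bounds. By Liouville's theorem $U_g=E_{\xi_g}*(f_g-\dv(U_g\otimes U_g))$, which is \eqref{mild}. This proves (b). As $U_g\otimes U_g\in L^2$, Plancherel's theorem also gives $\n U_g\in L^2$, so $v_g\in\D_\B$.

Finally, we test \eqref{frozen} with truncations of $H_a$, integrate by parts in the nonlinear term, and use \eqref{uH}. In the limit,
\[
a\cdot\omega_g=\la\,a\cdot\omega_{u_g}+\int_{\R^3}(v_g-\xi_g)\cdot\n H_a\cdot v_g .
\]
The integral is a quadratic form in $v_g$, bounded for the norm of $Y$ because $\n H_a\in L^p$ for $1<p\le2$. So (c) follows from \eqref{vY}.
\end{proof}

We can now show that the angular velocity of any weak solution follows that of the frozen states.

\begin{prop}\label{P1}
Let $(v,g)$ be a weak solution, and set $r(t):=\omega(t)-\omega_{g(t)}$.
\begin{enumerate}
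\item[\rm(a)] For all $T>0$, $\ \|r\|_{L^2(0,T)}\ls\|v_0\|_2+\la+\la^{3/4}\|\omega\|_{L^2(0,T)}$.
\item[\rm(b)] If $\omega\in L^2(0,\infty)$, then $r(t)\to0$ and $\xi(t)-\xi_{g(t)}\to0$ as $t\to\infty$. Moreover $v-v_g\in L^2(0,\infty;H^1(B_R))$ for every $R$.
\item[\rm(c)] If $\|v_0\|_2+\|\omega\|_{L^2(0,\infty)}\ls\la$, then $r=-\dot\beta+r_1+r_2$, where
\[
\sup_t|\beta|\ls\la,\qquad\|r_1\|_{L^2(0,\infty)}\ls\la^{7/4},\qquad\|r_2\|_{L^1(0,\infty)}\ls\la^{3/4}.
\]
\end{enumerate}
\end{prop}
\begin{proof}
{\em Step 1. The comparison flow.} The functions $\xi,\omega$ are locally bounded and determine the motion of the body in an inertial frame. In that frame, consider the force that vanishes for $t<0$ and, for $t\ge0$, is the field $f_{g(t)}$ carried rigidly with the body. Let $U$ be the corresponding solution of Lemma \ref{L2}, written in the body frame. With $N(V,u):=(u-V)\cdot\n u+\omega_V\times u$ and $g=g(t)$, we have
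\begin{equation}\label{UU}
U_t-\Delta U+N(V,U)+\n p=f_g,\qquad-\Delta U_g+N(\xi_g,U_g)+\n p_g=f_g .
\end{equation}
Let $z:=U-U_g$, let $\bar z(t)$ be its mean over $B_*$, and define
\[
b:=\Lambda(z-\bar z),\qquad\Phi:=v_g+z-b=U+\Lambda(v_g-z+\bar z),\qquad w:=v-\Phi .
\]
Then $\Phi=v_g+\bar z$ in $\B$ and $\Phi=U$ outside $B_*$. By Lemmas \ref{L2} and \ref{L4} and by \eqref{UU}, $\Phi$ is in the class \eqref{test}, and
\begin{equation}\label{Phi}
\|\Phi(t)\|_{3,\infty}+\|\Phi(t)\|_{H^1(B_*)}+\|\Phi(0)\|_2\ls\la .
\end{equation}
We also have
\begin{equation}\label{rd}
r=\omega_w,\qquad\eta:=|\xi-\xi_g|=|\bar z+\xi_w| .
\end{equation}

{\em Step 2. The influence of the past.} Fix $t$, put $e:=g(t)$, and use the inertial frame that coincides with the body frame at time $t$. For $0\le\tau\le t$ let $h(\tau)$ and $Q(\tau)$ be the position and the rotation of the body at time $t-\tau$. Thus
\[
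h(0)=0,\quad Q(0)=I,\quad h'=-Q\,\xi(t-\tau),\quad|Q'|\ls|\omega(t-\tau)|,\quad Q\,g(t-\tau)=e .
\]
The fields $U(t)$ and $U_e$ are produced by forces whose values at time $t-\tau$ are, respectively,
\[
Qf_{g(t-\tau)}(Q^\top(x-h))\,1_{\tau\le t}\qquad\text{and}\qquad f_e(x-\tilde h),\quad\tilde h:=-\tau\xi_e .
\]
Extend $\omega$ and $\eta$ by zero to negative times, and set
\[
I_\omega:=\int_{t-\tau}^t|\omega|,\qquad I_\eta:=\int_{t-\tau}^t\eta,\qquad\theta(\tau):=1+\la\sqrt\tau .
\]
For $\tau\le t$ we have $|Q-I|+|g(t-\tau)-e|\ls I_\omega$. Lemma \ref{L4} then gives
\begin{equation}\label{hist}
\|Qf_{g(t-\tau)}(Q^\top\cdot)-f_e\|_{H^2}\ls\la I_\omega,\quad|h-\tilde h|\ls I_\eta+\la\tau I_\omega,\quad-e\cdot h\ge2c_0\la\tau-I_\eta .
\end{equation}

Call a point $y$ {\em high} if $\tau\le\la^{-2}$ or $-e\cdot y\ge c_0\la\tau$. High points form a convex set, which contains $\tilde h$. Let $\phi\in H^2$ be supported in $\overline{B_*}$. We have
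\[
\phi(x-y)=\dv F,\qquad F:=-e\otimes\int_0^\infty\phi(x-y+se)\,ds .
\]
Here $[F]\ls\|\phi\|_{H^2}$, and $[F]$ is supported in a half-cylinder of fixed radius that starts near $y$ in the direction $-e$. Integrating $\mu_\tau^{15/14}$ over it, we obtain
\begin{equation}\label{s1}
|F|_\tau\ls\hat\tau^{1/2}\|\phi\|_{H^2}\ \text{ for all }y,\qquad|F|_\tau\ls\hat\tau^{1/2}\theta^{-5/2}\|\phi\|_{H^2}\ \text{ for high }y .
\end{equation}
Likewise, $\phi(x-y)-\phi(x-\tilde y)=\dv F$ with $F:=(\tilde y-y)\otimes\int_0^1\phi(x-\tilde y-s(y-\tilde y))ds$, and
\begin{equation}\label{s2}
|F|_\tau\ls|y-\tilde y|\,\theta^{-7/2}\|\phi\|_{H^2}\quad\text{if $y$ and $\tilde y$ are high.}
\end{equation}
We claim that the difference of our two forces equals $\dv F(\tau)$, with
\begin{equation}\label{F}
|F(\tau)|_\tau\ls\la\hat\tau^{1/2}\theta^{-5/2}(I_\omega+1_{\tau>t})+\la\theta^{-1}I_\eta .
\end{equation}
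For $\tau>t$ this is \eqref{s1}. If $\tau\le t$ and $h$ is high, it follows from \eqref{hist}--\eqref{s2} and $\la\tau\le\hat\tau^{1/2}\theta$. If $h$ is not high, then $\tau>\la^{-2}$ and $I_\eta\ge c_0\la\tau$ by \eqref{hist}. In this case the first bound in \eqref{s1}, applied to each force, gives $|F|_\tau\ls\la\hat\tau^{1/2}\ls\la\theta^{-1}I_\eta$.

Since $I_\omega$ and $I_\eta$ increase with $\tau$, a supremum in $\tau$ can be bounded by a sum over $\tau=1,2,4,\dots$ Thus Lemma \ref{L3} applies, with constant multiples of
\begin{align*}
M_0(t)&:=\la\sum_\tau\big(\tau^{-3/8}\theta^{-5/2}I_\omega+\tau^{-7/8}\theta^{-1}I_\eta\big)+\la(1+t)^{-3/8}\theta(t)^{-5/2},\\
M_1(t)&:=\la\sum_\tau\big(\tau^{-7/8}\theta^{-5/2}I_\omega+\tau^{-11/8}\theta^{-1}I_\eta\big)+\iota(t),\qquad\iota(t):=\la(1+t)^{-7/8}\theta(t)^{-5/2}.
\end{align*}
Let $\|\cdot\|_T$ denote the norm of $L^2(0,T)$, and write $\|\n w\|_T$ for that of $t\mapsto\|\n w(t)\|_2$. We have $\|I_\omega\|_T\le\tau\|\omega\|_T$ and $\|I_\eta\|_T\le\tau\|\eta\|_T$. Also $\sum_\tau\tau^\alpha\theta^{-\gamma}\ls\la^{-2\alpha}$ if $0<2\alpha<\gamma$. Hence
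\[
\|M_0\|_T\ls\la^{-1/4}\|\omega\|_T+\la^{3/4}\|\eta\|_T+\la^{3/4},\qquad\|M_1-\iota\|_T\ls\la^{3/4}\|\omega\|_T+\la\|\eta\|_T .
\]
By \eqref{rd} and Lemma \ref{L3}, $\eta\ls M_0+\|\n w\|_2$. All these norms are finite, so we may absorb $\la^{3/4}\|\eta\|_T$. Setting $\varrho:=M_1+\la M_0+\la|\omega|$, we conclude that
\begin{equation}\label{rho}
\|\varrho-\iota\|_T\ls\la^{3/4}\|\omega\|_T+\la\|\n w\|_T+\la^{7/4},\quad\|\iota\|_{L^2(0,\infty)}\ls\la,\quad\|\iota\|_{L^1(0,\infty)}\ls\la^{3/4}.
\end{equation}

{\em Step 3. The residual.} For $\varphi\in\V$ put
\[
\E(\varphi):=\langle\Phi_t,\varphi\rangle+(\n\Phi,\n\varphi)+\mathsf n(\Phi,\varphi)-\la g\cdot\xi_\varphi .
\]
We show that, for a.e. $t$,
\begin{equation}\label{res}
|\E(\varphi)|\ls(\varrho+\la\|\n w\|_2)\|\n\varphi\|_2 .
\end{equation}
By density we may assume that $\varphi$ has bounded support. We subtract \eqref{frozen} and the difference of the equations \eqref{UU} tested with $\varphi$. This gives
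\begin{align*}
\E(\varphi)={}&\big(\rho\Phi_t-U_t+(\rho-1)\,\omega\times\Phi,\varphi\big)-(\n b,\n\varphi)\\
&+\big(N(V,\Phi)-N(\xi_g,v_g)-N(V,U)+N(\xi_g,U_g),\varphi\big)-(w\cdot\n\varphi,\Phi).
\end{align*}
The last term is $\ls\la\|\n w\|_2\|\n\varphi\|_2$, by \eqref{Phi} and the embedding $\D\subset L^{6,2}$. In the other three terms the integrand vanishes outside $B_*$. By \eqref{UU},
\[
U_t=\Delta z-\PP\dv(U\otimes U-U_g\otimes U_g)+(V-\xi_g)\cdot\n U+\xi_g\cdot\n z-\omega\times U .
\]
In $L^2(B_*)$ the time derivatives of $v_{g(t)}$ and $U_{g(t)}$ are $O(\la|\omega|)$. So Lemma \ref{L3} and Poincar\'e's inequality give
\begin{equation}\label{zt}
\|U_t\|_{L^2(B_*)}+\|z_t\|_{L^2(B_*)}+\|\Phi_t\|_{L^2(B_*)}+\|\n b\|_2\ls\varrho+\la\eta .
\end{equation}
Finally, $\Phi,v_g,U,U_g$ are $O(\la)$ in $H^1(B_*)$. Therefore both $N(V,\Phi)-N(\xi_g,v_g)$ and $N(V,U)-N(\xi_g,U_g)$ are bounded in $L^{3/2}(B_*)$ by
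\[
C\la(\|z\|_{H^1(B_*)}+\eta+|\omega|)\ls\varrho+\la\eta .
\]
As $\la\eta\ls\varrho+\la\|\n w\|_2$, \eqref{res} follows.

{\em Step 4. Conclusion.} We combine \eqref{EI} with \eqref{weak} for $\varphi=\Phi$, and use $\mathsf n(\Phi,\Phi)=0$. The result is
\[
\tfrac12\langle w,w\rangle\Big|_0^T+\int_0^T\|\n w\|_2^2\,dt\le-\int_0^T\E(w)\,dt .
\]
By \eqref{Phi}, \eqref{rho} and \eqref{res},
\begin{equation}\label{w}
\|w(T)\|_2+\|\n w\|_T\ls\|v_0\|_2+\la+\la^{3/4}\|\omega\|_T ,
\end{equation}
which proves (a).

Next, let $\varphi\in\V$ be independent of time, and either of bounded support or equal to some $H_a$. From \eqref{weak},
\[
\frac d{dt}\langle w,\varphi\rangle+(\n w,\n\varphi)=\mathsf n(\varphi,w)-\E(\varphi).
\]
In $\mathsf n(\varphi,w)$ we write $v-V=\Phi+w-\xi-\omega\times x$. We have $|\xi|\ls\la+\|\n w\|_2$, $\n\varphi\in L^{6/5}\cap L^2$ and $|x|\n\varphi\in L^2$. Hence
\begin{equation}\label{nf}
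\Big|\frac d{dt}\langle w,\varphi\rangle+(\n w,\n\varphi)\Big|\le C_\varphi\big(\varrho+\la\|\n w\|_2+|\omega|\,\|w\|_2+\|\n w\|_2^2\big).
\end{equation}

Suppose $\omega\in L^2(0,\infty)$. Then $w$ is bounded in $L^2$, and $\|\n w\|_2$, $\varrho$, $M_0$, $\eta$ belong to $L^2(0,\infty)$. For $\varphi$ of bounded support, $\langle w,\varphi\rangle$ is in $L^2(0,\infty)$ and, by \eqref{nf}, its derivative is in $L^1+L^2$. So it tends to zero. Thus $w(t)\to0$ weakly in $L^2$, and $\xi_w,\omega_w\to0$. By \eqref{zt}, $\bar z\in H^1(0,\infty)$, so $\bar z\to0$. Now (b) follows from \eqref{rd}, from $v-v_g=w+z-b$ and from Lemma \ref{L3}.

For (c), define $\beta$ by $a\cdot\beta:=\langle w,H_a\rangle$. Since $(\n w,\n H_a)=a\cdot r$, the right side of \eqref{nf} bounds $|\dot\beta+r|$. By \eqref{rho} and \eqref{w}, $|\beta|\ls\la$, the function $\iota+\|\n w\|_2^2$ is $O(\la^{3/4})$ in $L^1(0,\infty)$, and the remaining terms are $O(\la^{7/4})$ in $L^2(0,\infty)$.
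\end{proof}

\section{Main Results}
Let $Z:=\{g\in S^2:\omega_g=0\}$, so that $(v_g,g)$ is a steady fall for each $g\in Z$. We say that a weak solution {\em settles} if there are points $g_*(t)\in Z$ such that, for every $R$,
\begin{equation}\label{settle}
\lim_{t\to\infty}\Big(|g(t)-g_*(t)|+|\xi(t)-\xi_{g_*(t)}|+|\omega(t)|+\int_t^{t+1}\|v(s)-v_{g_*(t)}\|^2_{H^1(B_R)}ds\Big)=0 .
\end{equation}
If $Z$ is finite, then $g_*(t)$ is eventually constant, and the solution converges to a single steady fall. We shall use the equation for the orientation in the form
\begin{equation}\label{ode}
\dot g=X(g)+g\times r,\qquad X(g):=g\times\omega_g .
\end{equation}

\subsection{Bodies with three planes of symmetry}
Suppose that $\B$ is invariant under reflection in each coordinate plane. By our choice of origin, the center of mass is then the center of symmetry; the mass distribution is otherwise arbitrary. The linear map $g\mapsto\omega_{u_g}$ and the quadratic map $\Gamma$ transform like $\omega_g$ in Lemma \ref{L4}(d). Therefore
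\[
\omega_{u_g}=0,\qquad\Gamma(g)=(c_{23}\,g_2g_3,\ c_{31}\,g_3g_1,\ c_{12}\,g_1g_2),
\]
with numbers $c_{ij}$ that depend only on the shape. Setting $c_{ji}=-c_{ij}$ and $c_{ii}=0$, we have
\begin{equation}\label{cij}
(g\times\Gamma(g))_i=g_i\sum_jc_{ij}\,g_j^2 .
\end{equation}
Our sign condition is the following.
\begin{itemize}
\item[(S)] There are real numbers $l_1,l_2,l_3$ such that, for each $i\ne j$, either $(l_i-l_j)c_{ij}>0$, or else $l_i=l_j$ and $\B$ is invariant under the rotations of the $(x_i,x_j)$-plane.
\end{itemize}
It holds if $c_{12},c_{23},c_{31}$ are nonzero and not all of the same sign. For a body of revolution about the $x_3$-axis with fore-and-aft symmetry, it holds as soon as $c_{31}\neq0$. We denote by $P$ the orthogonal projection onto the eigenspace of the largest eigenvalue of $\operatorname{diag}(l_1,l_2,l_3)$.

\begin{tho}\label{T1}
Assume {\rm(S)}. There are $\la_0,C>0$, depending only on the body, such that the following holds for $0<\la\le\la_0$.
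\begin{enumerate}
\item[\rm(i)] $Z$ is the set of unit eigenvectors of $\operatorname{diag}(l_1,l_2,l_3)$, and $\xi_g$ is parallel to $g$ for $g\in Z$. Every weak solution settles, whatever its initial data.
\item[\rm(ii)] If $\|v_0\|_2\le\la$, in particular if the system starts from rest, and if $|Pg_0|\ge C\la^{3/4}$, then $|Pg(t)|\to1$ as $t\to\infty$.
\end{enumerate}
\end{tho}

The proof uses the following criterion.

\begin{lemma}\label{L5}
Suppose that $L\in C^1(S^2)$, which may depend on $\la$, satisfies $\n L\cdot X\ge|\omega_g|^2$ and $|\n L|\ls|\omega_g|$, where $\n L$ is the tangential gradient. Then every weak solution settles, and
\[
\|\omega\|_{L^2(0,\infty)}\ls\|v_0\|_2+\la+(\operatorname{osc}L)^{1/2}.
\]
\end{lemma}
\begin{proof}
By \eqref{ode}, $\frac d{dt}L(g)\ge\frac12|\omega_g|^2-C|r|^2$. Thus $\|\omega\|_T\ls(\operatorname{osc}L)^{1/2}+\|r\|_T$, and the estimate follows from Proposition \ref{P1}(a). The function $\omega_{g(t)}$ is then in $L^2(0,\infty)$ and its derivative is $O(\la|\omega|)$, so it tends to zero. By compactness, $\operatorname{dist}(g(t),Z)\to0$. Take for $g_*(t)$ a point of $Z$ nearest to $g(t)$. Since $\int_t^{t+1}|\dot g|\to0$, \eqref{settle} follows from Proposition \ref{P1}(b) and Lemma \ref{L4}(a).
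\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
(i) Let $Z_0$ be the set of unit eigenvectors, and $d(g):=\operatorname{dist}(g,Z_0)$. Then $d^2$ is comparable to $\sum_{l_i\ne l_j}g_i^2g_j^2$. By Lemma \ref{L4}(d), if $g$ lies in a plane of symmetry, then $\xi_g$ lies in that plane and $\omega_g$ is normal to it. Each $g\in Z_0$ lies in two such planes. Hence $\xi_g$ is parallel to $g$ and $\omega_g=0$, and likewise $\Gamma(g)=0$. Lemma \ref{L4}(c) now gives
\[
|\omega_g-\la^2\Gamma(g)|\ls\la^{23/8}d(g),\qquad|\omega_g|\ls\la^2d(g).
\]
The function $L_0(g):=\sum l_ig_i^2$ satisfies $|\n L_0|\ls d$. By \eqref{cij} and (S),
\[
\n L_0\cdot X=2\la^2\sum_{i<j}(l_i-l_j)c_{ij}\,g_i^2g_j^2+O(\la^{23/8}d^2)\ge c\la^2d^2 .
\]
It follows that $|\omega_g|$ is comparable to $\la^2d$, so $Z=Z_0$. Lemma \ref{L5} applies with $L$ a constant multiple of $\la^2L_0$.

(ii) Since $\operatorname{osc}L\ls\la^2$, the hypothesis of Proposition \ref{P1}(c) is satisfied. Put $G:=g+g\times\beta$, so that $|G-g|\ls\la$. By \eqref{ode},
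\[
\dot G=X(g)+s_1+s_2,\qquad s_1:=g\times r_1+\dot g\times\beta,\quad s_2:=g\times r_2,
\]
with $\|s_1\|_{L^2(0,\infty)}\ls\la^{7/4}$ and $\|s_2\|_{L^1(0,\infty)}\ls\la^{3/4}$. By symmetry $X_i$ vanishes where $g_i=0$. So Lemma \ref{L4}(c) gives $X_i=\la^2g_i(\sum_jc_{ij}g_j^2+O(\la^{7/8}))$. With (S), this implies
\[
|PX(g)|\ls\la^2|Pg|,\qquad Pg\cdot X(g)\ge c\la^2|Pg|^2\quad\text{if }|Pg|\le\tfrac12 .
\]
Let $\varepsilon:=K\la^{3/4}$ with $K\ge1$, take $\la$ so small that $3\varepsilon\le\frac12$, and suppose $|Pg_0|\ge3\varepsilon$. Then $y:=|PG|$ satisfies $y(0)\ge2\varepsilon$. Whenever $\varepsilon\le y\le2\varepsilon$ we have
\[
\dot y\ge c'\la^2\varepsilon-|s_1|-|s_2|\ge-\frac{|s_1|^2}{4c'\la^2\varepsilon}-|s_2| .
\]
If $y$ went down from $2\varepsilon$ to $\varepsilon$, integration would give $\varepsilon\ls\la^{3/2}/\varepsilon+\la^{3/4}$. This is false for $K$ large. Hence $y>\varepsilon$, and $|Pg|\ge\varepsilon/2$, for all times. On $Z$ the function $|Pg|$ takes only the values $0$ and $1$, so (ii) follows from (i).
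\end{proof}

\begin{rem}\label{R1}
The orientations excluded in (ii) form a set of measure $O(\la^{3/4})$. Some must be excluded. If a homogeneous body is released from rest with any principal axis vertical, the Galerkin construction can be carried out among symmetric fields, and it gives a solution that never turns.
\end{rem}

\subsection{Ellipsoids and cylinders}
Here we verify (S) for the classical shapes.

\begin{tho}\label{T2}
Let $\B$ be a homogeneous ellipsoid with arbitrary semi-axes, or a homogeneous circular cylinder whose ratio of length to diameter is sufficiently large or sufficiently small. Then {\rm(S)} holds. Hence, for small $\la$, every weak solution settles into a vertical fall along a principal axis. Under the assumptions of Theorem \ref{T1}{\rm(ii)} the body ends broadside-on: the ellipsoid with a shortest axis vertical, the long cylinder with its axis horizontal, and the flat cylinder with its axis vertical.
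\end{tho}

Let $\B$ be the ellipsoid with semi-axes $a_1,a_2,a_3$. For $s\ge0$ put $A_i:=a_i^2+s$, $J:=(A_1A_2A_3)^{1/2}$, and
\[
\chi(s):=\int_s^\infty\frac{dt}{J},\quad\alpha_i(s):=\int_s^\infty\frac{dt}{A_iJ},\quad m_i:=\chi+a_i^2\alpha_i,\quad\ell:=a_1^2\alpha_1+a_2^2\alpha_2,\quad\kappa:=\frac{2s}J .
\]
Also set $n_i(s):=m_i(0)-m_i(s)\ge0$. We parametrize $\Omega$ by $x_i=A_i^{1/2}y_i$, with $s>0$ and $y\in S^2$, and put $p_i:=x_i/A_i$. Let $\mathsf m$ be the uniform probability measure on $S^2$. Then
\begin{equation}\label{coord}
\n s=2p/|p|^2,\qquad dx=2\pi J|p|^2\,d\mathsf m(y)\,ds .
\end{equation}
Finally, let $q(s):=\int p_1^2p_2^2|p|^{-2}d\mathsf m>0$.

\begin{lemma}\label{L6}
For the ellipsoid,
\begin{equation}\label{c21}
c_{21}=\frac{3\,(a_1^2-a_2^2)}{512\pi^2(a_1^2+a_2^2)}\,\mathcal I,\qquad\mathcal I:=\int_0^\infty\Big\{\frac\ell3\int_0^s\frac{t\,dt}{A_1A_2J}+\kappa q\,(n_1+n_2+2\ell)\Big\}ds>0 .
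\end{equation}
\end{lemma}
\begin{proof}
Put $\delta:=a_1^2-a_2^2$. The functions $\chi$ and $\alpha_ix_i$ are harmonic in $\Omega$. With $\phi:=(-a_2^2\alpha_2x_2,\,a_1^2\alpha_1x_1,\,0)$, the Stokes flows of Oberbeck \cite{Ob} and Edwardes \cite{Ed} are
\begin{equation}\label{OE}
\begin{aligned}
u&:=\chi g-(x\cdot g)\n\chi+\n\sum_ia_i^2g_i\alpha_ix_i=\sum_im_ig_ie_i+\kappa\,(g\cdot p)\frac p{|p|^2},\\
H&:=\phi-\sum_ix_i\n\phi_i=\ell\,e_3\times x+\kappa\,\delta\,p_1p_2\frac p{|p|^2}.
\end{aligned}
\end{equation}
Both are rigid on $\partial\Omega$, because $\kappa(0)=0$. At infinity $\chi\sim2/|x|$ and $\alpha_i\sim2/(3|x|^3)$. Comparing with the Stokeslet and its first derivatives, we see that $u$ carries the force $16\pi g$ and no torque, while $H$ carries the torque $\frac{16\pi}3(a_1^2+a_2^2)e_3$ and no force. So, by \eqref{Gamma},
\begin{equation}\label{norm}
c_{21}\,g_1g_2=\frac3{(16\pi)^3(a_1^2+a_2^2)}\int_\Omega w\cdot\n w\cdot H,\qquad w:=u-\xi_u .
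\end{equation}
Now $w\cdot\n w=\curl u\times w+\frac12\n|w|^2$. The gradient does not contribute, since $w=0$ on $\partial\Omega$, $|w|^2=|\xi_u|^2+O(|x|^{-1})$, and $H=O(|x|^{-2})$ has zero flux. Also $\curl u=2\n\chi\times g=-4\,p\times g/(J|p|^2)$. Thus \eqref{coord} gives
\begin{equation}\label{Lamb}
\int_\Omega w\cdot\n w\cdot H=8\pi\int_0^\infty\!\!\int_{S^2}\big\{(g\cdot w)(p\cdot H)-(p\cdot w)(g\cdot H)\big\}\,d\mathsf m\,ds .
\end{equation}
From \eqref{OE} and $p\cdot(e_3\times x)=\delta p_1p_2$ we find
\begin{align*}
g\cdot w&=-\sum_in_ig_i^2+\kappa\frac{(g\cdot p)^2}{|p|^2},&p\cdot H&=\delta(\ell+\kappa)\,p_1p_2,\\
p\cdot w&=\sum_i(\kappa-n_i)g_ip_i,&g\cdot H&=\ell\,(g_2x_1-g_1x_2)+\kappa\,\delta\,p_1p_2\frac{g\cdot p}{|p|^2}.
\end{align*}
Terms that are odd in some $y_i$ have zero mean, and $\int p_ix_i\,d\mathsf m=\frac13$ for each $i$. So the inner integral in \eqref{Lamb} equals $g_1g_2$ times
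\[
2\delta\kappa q(\ell+\kappa)-\frac\ell3(n_2-n_1)-\delta\kappa q\,(2\kappa-n_1-n_2)=\frac\ell3(n_1-n_2)+\delta\kappa q\,(n_1+n_2+2\ell).
\]
Finally,
\[
n_1-n_2=\int_0^s\Big(\frac{a_1^2}{A_1}-\frac{a_2^2}{A_2}\Big)\frac{dt}J=\delta\int_0^s\frac{t\,dt}{A_1A_2J}.
\]
Hence \eqref{Lamb} equals $8\pi\delta\,\mathcal I\,g_1g_2$, and \eqref{c21} follows from \eqref{norm}.
\end{proof}

\begin{rem}
For the unit ball $\mathcal I=116/135$. This corresponds to the leading-order torque $-\frac{29\pi}{40}(a_1^2-a_2^2)\xi_1\xi_2$ about the $x_3$-axis on a nearly spherical ellipsoid translating with velocity $\xi$, in agreement with the coefficient found by Cox \cite{Cox}.
\end{rem}

We treat cylinders by comparison with inscribed spheroids.

\begin{lemma}\label{L7}
For small $\varepsilon$ one has $c_{21}>0$ for the flat cylinder $\{x_1^2+x_3^2\le1,\ |x_2|\le\varepsilon\}$ and for the long cylinder $\{|x_1|\le1,\ |x'|\le\varepsilon\}$, where $x':=(x_2,x_3)$.
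\end{lemma}
\begin{proof}
In this proof constants are independent of $\varepsilon$. Let $K$ be the cylinder and $S$ the inscribed spheroid, with semi-axes $(1,\varepsilon,1)$ or $(1,\varepsilon,\varepsilon)$. Fix $g=(e_1+e_2)/\sqrt2$, and write $u,H$ for $u_g,H_{e_3}$, with a superscript for the body. Then
\begin{equation}\label{split}
\tfrac12c_{21}=\int_{\R^3}u\cdot\n u\cdot H-\sum_j(\xi_u)_j\int_{\R^3}\partial_ju\cdot H .
\end{equation}
By the far-field bounds recalled after \eqref{uH}, the part of each integral outside $B_4$ is controlled by the $L^2(B_4)$ norms of the fields, and likewise for differences.

{\em Flat cylinders.} As $\varepsilon\downarrow0$ the spaces $\D_K$ and $\D_S$ increase, and the two unions have the same closure. Indeed, a field that is rigid in $K$ or in $S$ is a limit of its dilates, and these are rigid in a neighborhood of the limiting disk. By the trace theorem on that disk, $\xi_\varphi$ and $\omega_\varphi$ are bounded functionals on the closure. So by \eqref{uH} the pairs $(u^K,H^K)$ and $(u^S,H^S)$ converge in $\D$ to the same limit. By \eqref{split}, $c^K_{21}$ and $c_{21}^S$ have the same limit. It is positive by \eqref{c21} and Fatou's lemma.

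{\em Long cylinders.} Let $\LL:=\log(1/\varepsilon)$. For a spheroid with semi-axes $(a,b,b)$, where $1\le a\le2$ and $b\to0$,
\begin{equation}\label{asy}
\chi(0)=\frac2a\log\frac1b+O(1),\qquad a^2\alpha_1(0)=\frac2a\log\frac1b+O(1),\qquad b^2\alpha_2(0)=O(1).
\end{equation}
For $S$ this gives $n_1\ge c\LL$ on $1\le s\le2$, so $c_{21}^S\ge c\LL$ by \eqref{c21}. It suffices to show that $c_{21}^K-c_{21}^S=o(\LL)$.

The spheroid $S'$ with semi-axes $(1+1/\LL,\varepsilon\LL,\varepsilon\LL)$ contains $K$. Thus $\D_{S'}\subset\D_K\subset\D_S$, and the flows \eqref{uH} of a larger body are the orthogonal projections of those of a smaller one. For an ellipsoid,
\[
\|\n u_{e_j}\|_2^2=\frac{m_j(0)}{16\pi},\qquad\|\n H_{e_3}\|_2^2=\frac{3\ell(0)}{16\pi(a_1^2+a_2^2)} .
\]
By \eqref{asy} these numbers are $O(\LL)$, and they change by $O(\log\LL)$ from $S$ to $S'$. Let $y$ stand for $u^K-u^S$ or $H^K-H^S$. Since $(\xi_u)_j=g_j\|\n u_{e_j}\|_2^2$ for each of the three bodies, we obtain
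\begin{equation}\label{y}
\|\n y\|_2^2+|\xi_{u^K}-\xi_{u^S}|\ls\log\LL,\qquad|\xi_{u^S}|\ls\LL .
\end{equation}

We next show that $y$ is small in weaker norms. For $\psi\in C_0^\infty(B_5)$ let $\varphi\in\D$ solve the Stokes system in $\R^3$ with force $\psi$. By Poincar\'e's lemma, $\varphi=\curl\Theta$ in $B_5$ with $\|\Theta\|_{C^3}\ls\|\psi\|_{H^3}$. We subtract from $\Theta$ the gradient of
\[
\int_0^{x_1}\Theta_1(t,0)\,dt+x_2\Theta_2(x_1,0)+x_3\Theta_3(x_1,0).
\]
Then $\Theta$ vanishes on the $x_1$-axis, and $\|\Theta\|_{C^2}\ls\|\psi\|_{H^3}$. Let $\zeta$ be the product of a fixed cut-off in $x_1$, equal to $1$ on $[-1,1]$, and of a logarithmic cut-off in $|x'|$. The latter equals $1$ for $|x'|\le\varepsilon$ and $0$ for $|x'|\ge\sqrt\varepsilon$, and its derivatives of order $k=1,2$ are $O(|x'|^{-k}/\LL)$. Then $\varphi':=\curl(\zeta\Theta)$ equals $\varphi$ in $K$, and $\|\n\varphi'\|_2\ls\LL^{-1/2}\|\psi\|_{H^3}$. By \eqref{uH}, $y$ is orthogonal in $\D$ to all fields vanishing in $K$. So $(y,\psi)=(\n y,\n\varphi')$, and $\|y\|_{H^{-3}(B_5)}\ls\LL^{-1/2}\|\n y\|_2$. Interpolation gives
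\begin{equation}\label{y3}
\|y\|_{L^3(B_4)}\ls\LL^{-1/16}\|\n y\|_2 .
\end{equation}

For $S$ we have $a_i^2\alpha_i\le\chi\ls\log(2+1/|x'|)$, $\kappa\le2$ and $|p_1|\le1$. Thus \eqref{OE} yields $|u^S|+|H^S|\ls\log(2+1/|x'|)$ in $B_5$, and $u^S,H^S$ are bounded in $L^4(B_4)$. Their gradients are bounded in $L^{3/2}(B_4)$: where $|x'|>2\varepsilon$ this follows from interior estimates, and where $|x'|\le2\varepsilon$ from H\"older's inequality and the $O(\LL^{1/2})$ bound in $L^2$.

Together with \eqref{y}, these bounds show that the first integral in \eqref{split} is $O(\LL^{1/2}\log\LL)$ for both $K$ and $S$. They also show that $\int\partial_ju^S\cdot H^S$ is bounded and, by \eqref{y} and \eqref{y3}, that
\begin{align*}
\int\partial_ju^K\cdot H^K-\int\partial_ju^S\cdot H^S=\int\partial_ju^K\cdot(H^K-H^S)-\int(u^K-u^S)\cdot\partial_jH^S\longrightarrow0 .
\end{align*}
By \eqref{split} and \eqref{y}, $c_{21}^K-c_{21}^S=o(\LL)$.
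\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For an ellipsoid, Lemma \ref{L6} and a relabeling of the axes show that $c_{ij}$ has the sign of $a_j-a_i$. So (S) holds with $l_i=-a_i$, and $P$ is the projection onto the span of the shortest axes. By Lemma \ref{L7} and rotational symmetry, (S) holds with $l=(0,1,0)$ for the flat cylinder and with $l=(0,1,1)$ for the long one. The signs of the $c_{ij}$ do not change under dilations of the body. The conclusions now follow from Theorem \ref{T1}.
\end{proof}

\subsection{Arbitrary bodies of revolution}
For bodies of revolution, the approach to the set of steady falls requires neither fore-and-aft symmetry nor any information on the torque. In particular, it holds for homogeneous circular cylinders of every aspect ratio.

\begin{tho}\label{T3}
Let $\B$ be a body of revolution with center of mass on its axis. There is $\la_0>0$, depending only on the body, such that every weak solution settles if $0<\la\le\la_0$.
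\end{tho}
\begin{proof}
The origin lies on the axis, and every plane through the axis is a plane of symmetry. By Lemma \ref{L4}(d), $\omega_g$ vanishes when $g$ is on the axis, and otherwise it is normal to the plane containing $g$ and the axis. Thus $|X(g)|=|\omega_g|$. Moreover $X$ is continuous, tangent to the meridians, invariant under rotations about the axis, and zero at the poles. Integrating along meridians we obtain $L\in C^1(S^2)$ with $\n L=X$, and Lemma \ref{L5} applies.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Cox} R.G. Cox, The steady motion of a particle of arbitrary shape at small Reynolds numbers, {\em J. Fluid Mech.} 23 (1965).
\bibitem{DMS} V. Dabade, N.K. Marath, G. Subramanian, Effects of inertia and viscoelasticity on sedimenting anisotropic particles, {\em J. Fluid Mech.} 778 (2015).
\bibitem{Ed} D. Edwardes, Steady motion of a viscous liquid in which an ellipsoid is constrained to rotate about a principal axis, {\em Quart. J. Pure Appl. Math.} 26 (1892).
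\bibitem{EMT} S. Ervedoza, D. Maity, M. Tucsnak, Large time behaviour for the motion of a solid in a viscous incompressible fluid, {\em Math. Ann.} 385 (2023).
\bibitem{GaRev} G.P. Galdi, On the motion of a rigid body in a viscous liquid: a mathematical analysis with applications, {\em Handbook of Mathematical Fluid Dynamics}, Vol. I, North-Holland, 2002.
\bibitem{GaB} G.P. Galdi, {\em An Introduction to the Mathematical Theory of the Navier--Stokes Equations. Steady-State Problems}, 2nd ed., Springer, 2011.
\bibitem{GaLTB} G.P. Galdi, Large-time behavior of a rigid body of arbitrary shape in a viscous fluid under the action of prescribed forces and torques, {\em J. Math. Fluid Mech.} 25 (2023); arXiv:2212.11909.
\bibitem{GHS} G.P. Galdi, J.G. Heywood, Y. Shibata, On the global existence and convergence to steady state of Navier--Stokes flow past an obstacle that is started from rest, {\em Arch. Rational Mech. Anal.} 138 (1997).
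\bibitem{GM} G.P. Galdi, P. Maremonti, On the asymptotic behavior in time of the kinetic energy in a rigid body--liquid problem, arXiv:2402.07780.
\bibitem{GV} G.P. Galdi, A. Vaidya, Translational steady fall of symmetric bodies in a Navier--Stokes liquid, with application to particle sedimentation, {\em J. Math. Fluid Mech.} 3 (2001).
\bibitem{Hi} T. Hishida, Stability of time-dependent motions for fluid--rigid ball interaction, {\em J. Math. Fluid Mech.} 26 (2024); arXiv:2309.13127.
\bibitem{HM} T. Hishida, P. Maremonti, Navier--Stokes flow past a rigid body: attainability of steady solutions as limits of unsteady weak solutions, starting and landing cases, {\em J. Math. Fluid Mech.} 20 (2018).
\bibitem{KPS} G. Karch, D. Pilarczyk, M.E. Schonbek, $L^2$-asymptotic stability of singular solutions to the Navier--Stokes system of equations in $\R^3$, {\em J. Math. Pures Appl.} 108 (2017).
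\bibitem{KZ} G. Karch, X. Zheng, Time-dependent singularities in the Navier--Stokes system, {\em Discrete Contin. Dyn. Syst.} 35 (2015).
\bibitem{KC} R.E. Khayat, R.G. Cox, Inertia effects on the motion of long slender bodies, {\em J. Fluid Mech.} 209 (1989).
\bibitem{MT} D. Maity, M. Tucsnak, Motion of rigid bodies of arbitrary shape in a viscous incompressible fluid: wellposedness and large time behaviour, {\em J. Math. Fluid Mech.} 25 (2023).
\bibitem{Me} Y. Meyer, Wavelets, paraproducts, and Navier--Stokes equations, {\em Current Developments in Mathematics 1996}, International Press.
\bibitem{Ob} A. Oberbeck, Ueber station\"are Fl\"ussigkeitsbewegungen mit Ber\"ucksichtigung der inneren Reibung, {\em J. Reine Angew. Math.} 81 (1876).
\bibitem{Pa} F. Palma, Navier--Stokes flow past a translating body: attainability of the steady state as limit of an $L^p$ weak solution, arXiv:2610.28150.
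\bibitem{Se} D. Serre, Chute libre d'un solide dans un fluide visqueux incompressible. Existence, {\em Japan J. Appl. Math.} 4 (1987).
\bibitem{We} H.F. Weinberger, On the steady fall of a body in a Navier--Stokes fluid, {\em Proc. Sympos. Pure Math.} 23 (1973).
\bibitem{Ya} M. Yamazaki, The Navier--Stokes equations in the weak-$L^n$ space with time-dependent external force, {\em Math. Ann.} 317 (2000).
\end{thebibliography}
\end{document}
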